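\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dS}{\dot S^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Def}{\mathcal D_G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
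\newcommand{\tr}{\operatorname{tr}}

\title{Extremals and stability for the Folland-Stein inequality\\ beyond H-type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the extremals of the sharp $L^2$ Folland-Stein inequality on all step-two Carnot groups of large effective rank. For a fixed dimension of the second layer, these groups form an open class of asymptotically full measure. Up to symmetries there is exactly one extremal. It is nondegenerate, it is the only positive solution of Morse index one, and a global Bianchi-Egnell estimate holds. When the second layer is one-dimensional, we prove nondegeneracy, stability and finiteness of the number of extremals for every horizontal metric, with no rank condition. The proofs use no formula for the extremals.
\end{abstract}

\section{Introduction and main results}

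Let $G$ be a Carnot group of step two, with Lie algebra $\mathfrak g=V\oplus Z$, where $[V,V]=Z\ne0$ and $[\mathfrak g,Z]=0$. Fix any inner product on $V$, and put
\[
m=\dim V,\quad n=\dim Z,\quad Q=m+2n,\quad q=\frac{2Q}{Q-2},\quad p=q-1,\quad \kappa=\frac{Q(Q-2)}4.
\]
Each $\tau\in Z^*$ determines a skew map $J_\tau$ of $V$ through $\ip{J_\tau x}{x'}=\tau([x,x'])$. We call
\[
r=r(G)=\min_{\tau\ne0}\frac{\tr(J_\tau^*J_\tau)}{\norm{J_\tau}_{\mathrm{op}}^2}\in[2,m]
\]
the \emph{effective rank} of $G$. The case $r=m$ is exactly that of H-type groups. Choose linear coordinates $t_1,\dots,t_n$ on $Z$ so that the corresponding maps $J_\alpha$ satisfy
\begin{equation}\label{eq:norm}
\tr(J_\alpha^*J_\beta)=m\delta_{\alpha\beta}.\qquad\text{Then}\qquad \norm{J_\tau}_{\mathrm{op}}^2\le\frac mr|\tau|^2\quad(\tau\in\R^n).
\end{equation}
This choice only normalizes the Haar measure $\dd g=\dd x\dd t$.

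In exponential coordinates the horizontal fields are $X_i=\partial_{x_i}+\frac12\sum_\alpha(J_\alpha x)_i\partial_{t_\alpha}$. We write $\nabla_G=(X_1,\dots,X_m)$, $\Delta_G=\sum X_i^2$ and $\cE(f,h)=\int_G\nabla_Gf\cdot\nabla_Gh\dd g$. The energy space $\dS(G)$ consists of the real $f\in L^q(G)$ with $\cE(f)=\cE(f,f)<\infty$, and $C_c^\infty(G)$ is dense in it. The Folland-Stein inequality \cite{Fo} with its best constant reads
\begin{equation}\label{eq:FS}
\Def(f):=\cE(f)-S_G\norm f_{L^q(G)}^2\ge0,\qquad f\in\dS(G).
\end{equation}
Both terms are preserved by the similarities
\[
(\cU_{\lambda,\xi}f)(g)=\lambda^{(Q-2)/2}f\bigl(\delta_\lambda(\xi^{-1}g)\bigr),\qquad \delta_\lambda(x,t)=(\lambda x,\lambda^2t),\quad\lambda>0,\ \xi\in G.
\]
Let $\mathfrak M$ be the equality set of \eqref{eq:FS}. Its elements are multiples of \emph{solutions}, by which we always mean positive functions $u\in\dS(G)$ with
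\begin{equation}\label{eq:Y}
-\Delta_Gu=\kappa u^p.
\end{equation}
The Morse index of $u$ is that of the form $\cL_u(\varphi)=\cE(\varphi)-p\kappa\int u^{p-1}\varphi^2\dd g$, and $\cZ_u$ is the kernel of this form in $\dS(G)$. Extremal solutions have index one. We call $u$ \emph{nondegenerate} if $\cZ_u$ is spanned by the $m+n+1$ derivatives of $\cU_{\lambda,\xi}u$ at $(1,e)$.

In $\R^d$ the extremals were found by Aubin \cite{Au} and Talenti \cite{Ta}, and Bianchi and Egnell \cite{BE} showed that the deficit controls the squared distance to them. Jerison and Lee \cite{JL} classified the extremals on the Heisenberg group with its standard metric; see \cite{FL} for another proof and \cite{Lo05} for stability. The quaternionic and octonionic groups were treated in \cite{IMV,CLZ}. On H-type groups, Garofalo and Vassilev \cite{GV01} studied an explicit solution, and Q.~Yang \cite{QY} proved that it is extremal. Z.~Yang \cite{ZY} then proved uniqueness, nondegeneracy and stability on all H-type groups. Recent classifications of positive solutions \cite{JLi,Lin,Quat} concern particular H-type groups.

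All of this work rests on an explicit solution and on the Clifford relations. For given $m$ and $n$ there are only finitely many H-type groups, whereas step-two groups come in continuous families. On a general Carnot group extremals exist \cite{GV00,Va} and their decay is known \cite{BU,Lo19}. To our knowledge, their uniqueness, nondegeneracy and stability have not been established on any nonabelian Carnot group that is not of H-type. Our first result does this for most step-two groups.

Let $K$ be the compact group of automorphisms of $G$ that preserve $V$ and $Z$ and are isometric on $V$.

\begin{theorem}\label{Thm1}
For every $n\ge1$ there is $r_0(n)$ with the following property. If $\dim Z=n$ and $r(G)\ge r_0(n)$, there is a solution $U_G$ such that:
\begin{enumerate}
\item[(i)] every solution of Morse index one has the form $\cU_{\lambda,\xi}U_G$, and in particular
\[
\mathfrak M=\{c\,\cU_{\lambda,\xi}U_G:\ c\in\R,\ \lambda>0,\ \xi\in G\};
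\]
\item[(ii)] $U_G$ is nondegenerate and $K$-invariant;
\item[(iii)] there is $c_G>0$ with
\begin{equation}\label{eq:BE}
\Def(f)\ge c_G\inf_{z\in\mathfrak M}\cE(f-z)\qquad\text{for all }f\in\dS(G).
\end{equation}
\end{enumerate}
Moreover, for fixed $n$ and uniformly as $r(G)\to\infty$,
\begin{equation}\label{eq:const}
\Bigl(\frac{S_G}\kappa\Bigr)^{Q/2}=(1+o(1))\,|\Sph^m|\Bigl(\frac{\pi}{2e^2Q}\Bigr)^{n/2}.
\end{equation}
\end{theorem}

The hypothesis is satisfied by asymptotically almost every group. Indeed, a step-two group is specified by an $n$-dimensional subspace of $\mathfrak{so}(m)$, and a uniformly distributed subspace is spanned by $n$ independent Gaussian skew matrices. As $m\to\infty$, with probability tending to one, their operator norms are $O(\sqrt m)$ and their Hilbert-Schmidt Gram matrix is comparable to $m^2\mathrm I$. Hence $r\ge cm/n$.

The hypothesis does not require $G$ to be close to an H-type group, and the maps $J_\tau$ may have large kernels. For example, $r(G\times\R^k)=r(G)$, so the theorem covers $\mathbb H^\ell\times\R^k$ for all large $\ell$ and every $k$. It also covers the product of $N$ copies of any given step-two group, with their second layers identified, for large $N$. This construction multiplies $r$ by $N$.

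Our second result has no rank condition. The groups with $n=1$ are the Heisenberg groups with arbitrary horizontal metrics and their products with Euclidean spaces. They include the tangent groups of all contact sub-Riemannian manifolds.

\begin{theorem}\label{Thm2}
Let $\dim Z=1$. Then every extremal solution is nondegenerate and, after a translation, invariant under the identity component of $K$. There are only finitely many extremal solutions up to similarities, and \eqref{eq:BE} holds for some $c_G>0$.
\end{theorem}

The proof of Theorem~\ref{Thm1} has a variational part and a spectral part. The index condition is a Poincar\'e inequality for the probability measure proportional to $u^q\dd g$. We use it twice. First it shows that the Clifford relations, although false, hold approximately on most of the mass of $u$. Then it determines the linearized potential, with an error that is small compared with the spectral gap. This second step is an approximate form of the second-variation argument of Frank-Lieb and Hang-Wang \cite{FL,HW}, used on H-type groups in \cite{QY,ZY}.

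In the spectral part, stereographic projection in $x$ and the Fourier transform in $t$ lead to magnetic Laplacians on $\Sph^m$. We bound the resulting operator from below by a truncated sum of two number operators. The low modes of this sum correspond exactly to the amplitude and the symmetries, and the difference of two centered solutions is almost orthogonal to them. High dimension also plays a central role in the work on Euclidean stability in \cite{DEFFL} and on Heisenberg ground states in \cite{GS}.

Theorem~\ref{Thm2} comes from a dimension count. We bound the supremum of a Jacobi field by adapting the test functions and the differential inequality that Bakry and Ledoux \cite{BL} used for diameter estimates. The passage from a supremum bound to a multiplicity bound follows P.~Li \cite{PLi}.

Section~\ref{Sec2} contains the ground-state transform and the centering. Section~\ref{Sec3} determines the profile of a solution of index one. Section~\ref{Sec4} proves the spectral bound, and Section~\ref{Sec5} proves uniqueness and nondegeneracy. Section~\ref{Sec6} treats $n=1$ and stability.

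\section{Ground states, centering and compactness}\label{Sec2}

Put $s=|x|^2/4$ and $\rho=(s^2+|t|^2)^{1/4}$. We use the following known facts.

\begin{proposition}[\cite{GV00,Va,BU,Lo19}]\label{Prop:known}
Every $L^q$-normalized minimizing sequence for \eqref{eq:FS} has, after similarities, a subsequence converging in $\dS(G)$. Every nonzero extremal is a multiple of a solution. Every solution $u$ is smooth and satisfies $C^{-1}\le(1+\rho)^{Q-2}u\le C$, with $C$ depending on $u$.
\end{proposition}

The function $u_R=R^{Q-2}u\circ\delta_R$ solves $-\Delta_Gu_R=\kappa R^{-2}u_R^p$. For $R\ge1$ it is uniformly bounded above and below on $\{1/2<\rho<2\}$. Interior estimates therefore show that horizontal derivatives of $u$ of order $j$ are $O(\rho^{2-Q-j})$. It follows that $(\lambda,\xi)\mapsto\cU_{\lambda,\xi}u$ is a $C^1$ map into $\dS(G)$, whose derivatives at $(1,e)$ lie in $\cZ_u$.

These derivatives are linearly independent. Otherwise a nontrivial one-parameter group of similarities would fix $u$. It would preserve $\sup u$, hence consist of translations, and this contradicts the decay of $u$. Thus
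\begin{equation}\label{eq:lower}
\dim\cZ_u\ge m+n+1,
\end{equation}
with equality exactly when $u$ is nondegenerate.

For a solution $u$ define
\[
v=u^{-2/(Q-2)},\qquad M=\int_Gu^q\dd g,\qquad \dd\mu=M^{-1}v^{-Q}\dd g,\qquad \Gamma(\psi,\zeta)=v^2\nabla_G\psi\cdot\nabla_G\zeta.
\]
The symbols $\E$, $\Var$, $\Cov$ and $\norm\cdot_k$ refer to the probability measure $\mu$, and $\Gamma(\psi)=\Gamma(\psi,\psi)$. Equation \eqref{eq:Y} becomes
\begin{equation}\label{eq:v}
v\Delta_Gv=\tfrac Q2\bigl(1+|\nabla_Gv|^2\bigr).
\end{equation}
All extremal solutions have the same mass $M_0$, and $S_G=\kappa M_0^{2/Q}$.

Let $\cH=u^{-1}\dS(G)$. Integration by parts and density give
\begin{equation}\label{eq:gs}
\cE(u\psi,u\zeta)=M\,\E\bigl[\Gamma(\psi,\zeta)+\kappa\psi\zeta\bigr],\qquad\psi,\zeta\in\cH.
\end{equation}
In particular $\psi\nabla_Gu\in L^2(G)$ for $\psi\in\cH$, so $\cH$ is stable under composition with Lipschitz functions. It contains the constants. It also contains every locally Lipschitz $f$ with $|f|+|\nabla_Gf|=O(\rho^k)$, provided $Q>2k+4$. Inequality \eqref{eq:FS} takes the form
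\begin{equation}\label{eq:Sob}
\norm\psi_q^2\le(M/M_0)^{2/Q}\bigl(\E\psi^2+\kappa^{-1}\E\Gamma(\psi)\bigr).
\end{equation}
Since $(p-1)\kappa=Q$, we have $u\psi\in\cZ_u$ exactly when
\begin{equation}\label{eq:eig}
\E\Gamma(\psi,\zeta)=Q\,\E\psi\zeta\qquad\text{for all }\zeta\in\cH.
\end{equation}
Such a $\psi$ is smooth by hypoellipticity, and $\E\psi=0$. Likewise, $u$ has index one exactly when the symmetric form
\begin{equation}\label{eq:P}
\cP(\psi,\zeta)=\E\Gamma(\psi,\zeta)-Q\Cov(\psi,\zeta)
\end{equation}
is nonnegative on $\cH$. In that case, for $k\ge2$,
\begin{equation}\label{eq:Pk}
\norm{f-\E f}_k\le2k\,Q^{-1/2}\norm{\Gamma(f)^{1/2}}_k
\end{equation}
whenever the following test function lies in $\cH$. To prove it, subtract a median from $f$ and put $h=|f|^{k/2}\operatorname{sgn}f$. Then $\E h^2\le2\Var h\le2Q^{-1}\E\Gamma(h)$, and H\"older's inequality gives \eqref{eq:Pk}.

\begin{lemma}\label{Lem:bd}
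A nonzero $\psi\in\cH$ satisfying \eqref{eq:eig} is bounded. If $a_0=\sup\psi$, there is $c>0$ such that $\mu\{\psi>a_0-\delta\}\ge c\delta^{Q/2}$ for small $\delta>0$.
\end{lemma}
\begin{proof}
For $a>0$ put $h=(\psi-a)_+$ and $A(a)=\E h$, so that $-A'(a)=\mu\{\psi>a\}$ for almost every $a$. Testing \eqref{eq:eig} with $h$ and using \eqref{eq:Sob} gives $\norm h_q^2\le C(\E h^2+aA)$. For large $a$, H\"older's inequality allows us to absorb $\E h^2$. Since $A\le\norm h_q(-A')^{(Q+2)/(2Q)}$, we obtain $A\le Ca(-A')^{(Q+2)/Q}$. As long as $A>0$, this says
\[
-\bigl(A^{2/(Q+2)}\bigr)'\ge c\,a^{-Q/(Q+2)}.
\]
The right side is not integrable at infinity, so $\psi$ is bounded above. The same applies to $-\psi$.

For $a_0/2<a<a_0$ we have $\E h^2\le aA$, so the differential inequality holds there too. Integrating it gives $A(a_0-\delta)\ge c\delta^{(Q+2)/2}$. Finally, $A(a_0-\delta)\le\delta\mu\{\psi>a_0-\delta\}$.
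\end{proof}

We center solutions by means of the inverse stereographic projection
\[
\omega=(\omega',\omega_{m+1})=\Bigl(\frac{x}{1+s},\frac{1-s}{1+s}\Bigr)\in\Sph^m,\qquad \nabla_G\omega_i\cdot\nabla_G\omega_j=\frac{\delta_{ij}-\omega_i\omega_j}{(1+s)^2}.
\]
A solution is \emph{centered} if $\E\omega=0$ and $\E t=0$. The second expectation exists by Proposition~\ref{Prop:known}.

\begin{lemma}\label{Lem:center}
Every solution is mapped to a centered one by a similarity.
\end{lemma}
\begin{proof}
The law of $\omega$ is absolutely continuous. By Hersch's lemma \cite{He}, some M\"obius transformation of $\Sph^m$ moves its barycenter to zero. Every M\"obius transformation is a map $x\mapsto\lambda(x-x_0)$ followed by a rotation of the sphere, and the rotation can be omitted. The remaining map is induced by a similarity of $G$. A translation in $Z$ then gives $\E t=0$ without changing the law of $x$.
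\end{proof}

\section{The profile of a solution of index one}\label{Sec3}

In Sections~\ref{Sec3}--\ref{Sec5}, $n$ is fixed and $G$ runs through a sequence of groups with $r\to\infty$. Thus $m\to\infty$ and $m/Q\to1$. On each group, $u$ is a centered solution of index one. We omit the sequence index, and $O(\cdot)$, $o(\cdot)$ refer to this sequence. We write $f\approx c$ if $\norm{f-c}_k\to0$ for every finite $k$. This relation is compatible with sums and products.

The test functions in this section grow at most like a fixed power of $\rho$. For large $Q$ they therefore lie in $\cH$. For horizontal fields $Y$ of such growth, and fixed $k$, integration by parts gives
\begin{equation}\label{eq:ibp}
\E\bigl[v^k\operatorname{div}_GY\bigr]=(Q-k)\,\E\bigl[v^{k-1}\nabla_Gv\cdot Y\bigr].
\end{equation}
Put
\[
w=\frac v{1+s},\qquad y=\frac{\sqrt Q}2\,t,\qquad g_{\alpha\beta}=\ip{J_\alpha x}{J_\beta x}.
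\]
The matrix
\begin{equation}\label{eq:Pij}
\cP(\omega_i,\omega_j)=\E\bigl[w^2(\delta_{ij}-\omega_i\omega_j)\bigr]-Q\,\E\omega_i\omega_j
\end{equation}
is positive semidefinite. Its trace is $\Theta=m\E w^2-Q$.

\begin{lemma}\label{Lem:rough}
We have $v\approx2$, $s\approx1$, $w\approx1$ and $g_{\alpha\beta}\approx4\delta_{\alpha\beta}$. For every $k$ the norms $\norm{y_\alpha}_k$ are bounded, and $\E|y|^2\le n+o(1)$. Moreover,
\begin{equation}\label{eq:logw}
0\le Q\,\E\Gamma(\log w)=2n-\Theta+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Equations \eqref{eq:v} and \eqref{eq:ibp} with $Y=\nabla_Gv$ give
\begin{equation}\label{eq:gradv}
\E\bigl[v^k|\nabla_Gv|^2\bigr]=\frac Q{Q-2k-2}\,\E v^k.
\end{equation}
Thus $\cP(v^k,v^k)\ge0$ implies $\E v^{2k}=(1+o(1))(\E v^k)^2$. Taking $k=1,2,4,\dots$ shows that $v/\E v\approx1$.

Let $\ell=\log(1+s)$. Then $\Gamma(\ell)=sw^2$ and $v^2\Delta_G\ell=w^2\bigl(\frac m2(1+s)-s\bigr)$. Expand $\Gamma(\log v-\ell)$, and use \eqref{eq:gradv} with $k=0$ and \eqref{eq:ibp} with $k=2$, $Y=\nabla_G\ell$. This gives the exact identity
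\begin{equation}\label{eq:exact}
(Q-2)\E\Gamma(\log w)=Q-\E\bigl[w^2(m-2ns)\bigr]=2n\,\E\Gamma(\ell)-\Theta.
\end{equation}
Since $\Theta\ge0$, we have $\E\Gamma(\log v-\ell)\le\frac{2n}{Q-2}\E\Gamma(\ell)$. Also $\E\Gamma(\log v)=Q/(Q-2)$. The triangle inequality gives $\E\Gamma(\ell)\to1$. Now \eqref{eq:exact} proves \eqref{eq:logw}. In particular $\Theta=O(1)$ and $\E w^2\to1$.

By \eqref{eq:Pij}, $Q\,\E\omega_{m+1}^2\le\E w^2$. Hence $s\to1$ in probability, and the bounded function $(1+s)^{-1}$ satisfies $(1+s)^{-1}\approx1/2$. From $\E w^2\to1$ we get $\E v\to2$. Thus $v\approx2$ and $w\approx1$. Applying \eqref{eq:Pk} to $|x|$ gives $|x|-\E|x|\approx0$, and so $s\approx1$.

Let $\tau\in\R^n$ be a unit vector. By \eqref{eq:norm} and \eqref{eq:Pk}, $|J_\tau x|-\E|J_\tau x|\approx0$. The matrix $J_\tau^*J_\tau$ is nonnegative, with trace $m$ and norm at most $m/r$. Pairing it with the first $m\times m$ block of \eqref{eq:Pij} yields
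\[
0\le m\E w^2-\E\Bigl[(Q+w^2)\frac{|J_\tau x|^2}{(1+s)^2}\Bigr]\le\frac mr\,\Theta.
\]
Division by $m$ shows that $\E|J_\tau x|\to2$. Polarization gives $g_{\alpha\beta}\approx4\delta_{\alpha\beta}$.

Finally, $\E y_\alpha=0$ and $Q^{-1}\Gamma(y_\alpha)=v^2g_{\alpha\alpha}/16\approx1$. The assertions on $y$ follow from \eqref{eq:Pk} and $\cP\ge0$.
\end{proof}

The next estimate has the precision needed for the spectral argument.

\begin{proposition}\label{Prop:profile}
We have $\norm{Q\log w-n-\frac12|y|^2}_2\to0$.
\end{proposition}
\begin{proof}
Let $f=\sum_\alpha t_\alpha J_\alpha x=J_tx$. Then $x\cdot f=0$, and for $i,j\le m$,
\[
X_jf_i=(J_t)_{ij}+\frac12\sum_\alpha(J_\alpha x)_i(J_\alpha x)_j,\qquad
X_j\omega_i=\frac{\delta_{ij}}{1+s}-\frac{x_ix_j}{2(1+s)^2}.
\]
Summing over $i\le m$ and using \eqref{eq:norm}, we find
\[
\sum_i\Gamma(\omega_i,f_i)=\frac{v^2}{2(1+s)}\sum_\alpha g_{\alpha\alpha},\qquad
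\sum_i\Gamma(f_i)=v^2\Bigl(m|t|^2+\frac14\sum_{\alpha,\beta}g_{\alpha\beta}^2\Bigr),
\]
and $Q|f|^2=4\sum g_{\alpha\beta}y_\alpha y_\beta$. By Lemma~\ref{Lem:rough}, these three quantities have expectations
\[
4n+o(1),\qquad16\E|y|^2+16n+o(1),\qquad16\E|y|^2+o(1).
\]
For a unit vector $e\in V$, we have $\E[e\cdot f]=\sum_\alpha\Cov(t_\alpha,e\cdot J_\alpha x)$. Here $\Var t_\alpha=O(1/Q)$, while $\Var(e\cdot J_\alpha x)=O(1/r)$ uniformly in $e$, by $\cP\ge0$. Hence $Q|\E f|^2\to0$. Also $\sum_i\Cov(\omega_i,f_i)=\E[\omega'\cdot f]=0$. Therefore
\[
\sum_i\cP(\omega_i,f_i)=4n+o(1),\qquad\sum_i\cP(f_i,f_i)=16n+o(1).
\]
Testing the nonnegative form $\cP$ with the functions $\omega_i-f_i/4$ and summing gives
\begin{equation}\label{eq:Theta}
\Theta\ge n-o(1).
\end{equation}

Now put $\theta=|t|^2/8=|y|^2/(2Q)$. Then $\nabla_G\theta=f/8$ is orthogonal to $\nabla_Gs$, and $\Delta_G\theta=\frac1{16}\sum g_{\alpha\alpha}$. By \eqref{eq:ibp} and Lemma~\ref{Lem:rough},
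\[
Q\,\E\Gamma(\log w,\theta)=\frac Q{Q-2}\E\bigl[v^2\Delta_G\theta\bigr]=n+o(1),\qquad Q\,\E\Gamma(\theta)=\E|y|^2+o(1).
\]
Together with \eqref{eq:logw}, this gives
\[
0\le Q\,\E\Gamma(\log w-\theta)=\E|y|^2-\Theta+o(1).
\]
Since $\E|y|^2\le n+o(1)$, \eqref{eq:Theta} forces
\[
\Theta\to n,\qquad\E|y|^2\to n,\qquad Q\,\E\Gamma(\log w-\theta)\to0.
\]
The last limit and $\cP\ge0$ imply $\Var(Q\log w-|y|^2/2)\to0$.

It remains to find the mean. Put $\beta=2(\log w-\E\log w)$. Then $\norm\beta_2=O(1/Q)$. As $w\approx1$, it follows that $\E\log w\to0$ and $\norm{e^\beta-1}_2\to0$. The inequality $0\le e^\beta-1-\beta\le|\beta||e^\beta-1|$ gives $\E e^\beta=1+o(1/Q)$. Hence
\[
2\E\log w=\log\E w^2+o(1/Q)=\log\frac{Q+\Theta}m+o(1/Q)=\frac{3n+o(1)}Q.
\]
So the mean of $Q\log w-|y|^2/2$ tends to $n$.
\end{proof}

\section{Spherical and Hermite reduction}\label{Sec4}

Let $\sigma$ be the uniform probability measure on $\Sph^m$, regarded as a measure in $x$ through $\omega$. In this section and the next we rescale Haar measure to
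\begin{equation}\label{eq:Haar}
\dd g=(1+s)^m\dd\sigma\dd y=|\Sph^m|^{-1}(Q/4)^{n/2}\dd x\dd t.
\end{equation}
This changes $\cE$, $M$ and $M_0$ by a common factor and does not affect solutions or $\mu$. Norms and inner products without a subscript are those of $L^2(\dd\sigma\dd y)$, or of $L^2(\dd\sigma)$ for functions of $x$ alone.

The function $h=(1+s)^{-(m-2)/2}$ satisfies $-\Delta_Gh=\frac14m(m-2)(1+s)^{-2}h$. Put $\tilde\varphi=\varphi/h$. For $\varphi\in C_c^\infty(G)$, integration by parts gives
\begin{equation}\label{eq:B}
\cB(\varphi):=\frac1Q\Bigl(\cE(\varphi)-\frac{m(m-2)}4\norm{\tilde\varphi}^2\Bigr)=\frac1Q\int(1+s)^2|\nabla_G\tilde\varphi|^2\dd\sigma\dd y.
\end{equation}
Hence $\norm{\tilde\varphi}^2$ and $\cB(\varphi)$ are continuous on $\dS(G)$. The unitary Fourier transform in $y$ writes $\cB$ as the integral over $\tau\in\R^n$ of the forms
\[
b_\tau(F)=\Bigl\lVert\mathsf DF+i\,\frac{(1+s)^2}4(J_\tau\omega')F\Bigr\rVert^2,\qquad\mathsf D=Q^{-1/2}(1+s)\nabla_x.
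\]
Here $\sqrt Q\,\mathsf D$ is the gradient of $\Sph^m$ in an orthonormal frame. Let $\cN$ act as multiplication by $j$ on spherical harmonics of degree $j$. Since $j(j+m-1)\ge jm$,
\begin{equation}\label{eq:N}
\norm{\mathsf DF}^2\ge\frac mQ\ip{\cN F}F.
\end{equation}

\begin{lemma}\label{Lem:mag}
Fix $L,\delta>0$. For all sufficiently large $r$, all $\tau\in\R^n$ and all complex $F\in C_c^\infty(\R^m)$,
\[
b_\tau(F)\ge\bigl\langle\bigl(\min(\cN,2)+\min(|\tau|^2,L)-\delta\bigr)F,F\bigr\rangle.
\]
\end{lemma}
\begin{proof}
Otherwise the inequality fails along a subsequence for some $\tau$ and $F$ with $\norm F=1$. Then $b_\tau(F)\le L+2$. Write $\tau=|\tau|e$ with $|e|=1$.

\emph{Localization.} The functions $\omega_{m+1}$ and $|J_e\omega'|-1$ are $\sqrt{m/r}$-Lipschitz on $\Sph^m$. Their $L^2(\sigma)$ norms are $O(r^{-1/2})$, by the spherical Poincar\'e inequality and $\int|J_e\omega'|^2\dd\sigma=m/(m+1)$. Fix $\chi_0\in C_c^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$, and set
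\[
\chi=\chi_0\bigl(r^{1/4}\omega_{m+1}\bigr)\,\chi_0\bigl(r^{1/4}(|J_e\omega'|-1)\bigr).
\]
Then $\sup|\mathsf D\chi|\to0$, and $A=\{\chi\ne1\}$ satisfies $\sigma(A)\to0$.

The diamagnetic inequality gives $\norm{\mathsf D|F|}^2\le b_\tau(F)$. The logarithmic Sobolev inequality on the sphere \cite{MW} therefore gives
\[
\int|F|^2\log|F|^2\dd\sigma\le\frac2m\int\bigl|\nabla_{\Sph^m}|F|\bigr|^2\dd\sigma=O(1).
\]
Consequently $\int_A|F|^2\dd\sigma\to0$. Thus $\norm{F-\chi F}\to0$ and $b_\tau(\chi F)\le b_\tau(F)+o(1)$. The operator on the right of the asserted inequality is uniformly bounded, so we may replace $F$ by $\chi F$ and $\delta$ by $\delta/2$. We now have $\norm F\to1$, and uniformly on the support of $F$,
\begin{equation}\label{eq:supp}
s=1+o(1),\qquad|J_e\omega'|=1+o(1).
\end{equation}

\emph{The frequency is bounded.} The operators $P_j=\partial_{x_j}+\frac i4\sqrt Q\,(J_\tau x)_j$ satisfy
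\[
\sum_{j,k}(J_e)_{jk}P_jP_k=-\frac i4\sqrt Q\,m|\tau|,\qquad\int(1+s)^2|PF|^2\dd\sigma=Q\,b_\tau(F).
\]
Apply the first identity to $F$, multiply by $\overline F$, and integrate by parts against $(1+s)^2\dd\sigma$. The density of this measure has logarithmic gradient $-(m-2)x/(2(1+s))$. By \eqref{eq:norm} we obtain
\[
\frac14\sqrt Q\,m|\tau|\norm F^2\le\sqrt{\frac mr}\,Q\,b_\tau(F)+\frac m2\sqrt{Q\,b_\tau(F)}\,\bigl\lVert|J_ex|F\bigr\rVert.
\]
Since $|J_ex|=2+o(1)$ on the support of $F$, this shows that $|\tau|=O(1)$.

\emph{The mixed term is small.} It follows that $\norm{\mathsf DF}=O(1)$. By \eqref{eq:supp},
\[
\bigl|b_\tau(F)-\norm{\mathsf DF}^2-|\tau|^2\norm F^2\bigr|\le2Q^{-1/2}|\ip{\Omega F}F|+o(1),\qquad\Omega=(J_\tau x)\cdot\nabla_x.
\]
The field $\Omega$ generates rotations of $\Sph^m$. It preserves the harmonics of degree $j$ and has norm at most $j\norm{J_\tau}_{\mathrm{op}}$ on them. By \eqref{eq:norm} and \eqref{eq:N},
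\[
Q^{-1/2}|\ip{\Omega F}F|\le r^{-1/2}|\tau|\ip{\cN F}F\to0.
\]
Hence $b_\tau(F)\ge\ip{(\cN+|\tau|^2)F}F-o(1)$, a contradiction.
\end{proof}

On $L^2(\R^n)$ write $-\Delta_y+|y|^2/4=\cN_y+n/2$, where $\cN_y$ is the Hermite number operator. Its ground state is $e_0=(2\pi)^{-n/4}e^{-|y|^2/4}$. Define
\[
\cA=\min(\cN,2)+\min(\cN_y,2),\qquad W_L=\min(|y|^2/4,L).
\]

\begin{proposition}\label{Prop:spec}
For every $\delta>0$ there is $L$ such that, for all sufficiently large $r$,
\[
\cB(\varphi)+\ip{W_L\tilde\varphi}{\tilde\varphi}\ge\bigl\langle(\cA+\tfrac n2-\delta)\tilde\varphi,\tilde\varphi\bigr\rangle,\qquad\varphi\in\dS(G).
\]
\end{proposition}
\begin{proof}
Put $H_L=\min(-\Delta_y,L)+W_L$. We claim that $H_L\ge\min(\cN_y,2)+\frac n2-\frac\delta2$ on $L^2(\R^n)$ for large $L$. If not, take unit vectors $F_L$ violating this along a sequence $L\to\infty$. The numbers $\ip{H_LF_L}{F_L}$ are bounded. Hence the sequence and its Fourier transforms are both tight in $L^2$, and a subsequence converges strongly to a unit vector $F$. As $H_L$ increases with $L$, monotone convergence gives
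\[
\ip{\cN_yF}F\le\ip{\min(\cN_y,2)F}F-\delta/2,
\]
which is impossible.

Fix such an $L$. Integrate Lemma~\ref{Lem:mag}, with $\delta/2$ in place of $\delta$, over $\tau$, and apply the claim for each $x$. This proves the proposition on $C_c^\infty(G)$, and density extends it to $\dS(G)$.
\end{proof}

Let $\cF$ be the span of $1$, the $\omega_i$ and the $y_\alpha$. Let $\Pi_0$ and $\Pi$ be the orthogonal projections onto $\R e_0$ and $e_0\cF$. Then
\begin{equation}\label{eq:gap}
\cA\ge\mathrm I-\Pi_0,\qquad\cA\ge2(\mathrm I-\Pi).
\end{equation}

\section{The lower degrees and uniqueness}\label{Sec5}

For $\varphi=u\psi$ one has
\begin{equation}\label{eq:meas}
\tilde\varphi^2\dd\sigma\dd y=Mw^2\psi^2\dd\mu.
\end{equation}
We first complement Proposition~\ref{Prop:spec} by an upper bound.

\begin{lemma}\label{Lem:upper}
Let $\lambda\in\{0,1\}$ and $\varphi=u\psi\in\dS(G)$. Suppose that $\E\Gamma(\psi)\le\lambda Q\norm\psi_2^2$ and $\norm\psi_4\le C\norm\psi_2$, with $C$ fixed along the sequence. Then $\norm{\tilde\varphi}^2=(1+o(1))M\norm\psi_2^2$, and for each fixed $L$,
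\[
\cB(\varphi)+\ip{W_L\tilde\varphi}{\tilde\varphi}\le\bigl(\lambda+\tfrac n2+o(1)\bigr)\norm{\tilde\varphi}^2.
\]
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:meas}, $w\approx1$ and the Cauchy-Schwarz inequality. By \eqref{eq:gs}, \eqref{eq:B} and \eqref{eq:meas},
\[
\cB(\varphi)\le M\,\E\Bigl[\Bigl(\lambda+\frac{Q(Q-2)-m(m-2)w^2}{4Q}\Bigr)\psi^2\Bigr].
\]
Use $w^2\ge1+2\log w$ and $Q(Q-2)-m(m-2)=2n(Q+m-2)$. Proposition~\ref{Prop:profile} then bounds the fraction above by
\[
\frac{n(Q+m-2)}{2Q}-\frac{m(m-2)}{2Q^2}\,Q\log w=\frac n2-\frac{|y|^2}4+\varepsilon,\qquad\norm\varepsilon_2\to0.
\]
The error satisfies $|\E\varepsilon\psi^2|\le\norm\varepsilon_2\norm\psi_4^2$. Thus
\[
\cB(\varphi)\le M\,\E\bigl[(\lambda+\tfrac n2-W_L)\psi^2\bigr]+o\bigl(M\norm\psi_2^2\bigr).
\]
Since $W_L$ is bounded, inserting a factor $w^2$ in the expectation causes an error of the same kind. Now apply \eqref{eq:meas}.
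\end{proof}

\begin{lemma}\label{Lem:mass}
We have $\norm{M^{-1/2}\tilde u-e_0}\to0$ and $M\to M_\infty:=(2\pi)^{n/2}(4e)^{-n}$. In particular, $M/M_0\to1$.
\end{lemma}
\begin{proof}
Take $\psi=1$ and $\lambda=0$ in Lemma~\ref{Lem:upper}. Since $\delta$ is arbitrary in Proposition~\ref{Prop:spec}, we get $\ip{\cA\tilde u}{\tilde u}=o(M)$ and $\norm{\tilde u}^2=(1+o(1))M$. The first assertion follows from \eqref{eq:gap} and $\tilde u>0$.

By \eqref{eq:meas}, that assertion reads $\E[w^2(1-\sqrt Me_0/\tilde u)^2]\to0$. Hence $Me_0^2/\tilde u^2\to1$ in $\mu$-probability. On the other hand, $\tilde u^2=(1+s)^{-2n}w^{2-Q}$. By Lemma~\ref{Lem:rough} and Proposition~\ref{Prop:profile}, $\tilde u^2e^{|y|^2/2}\to(4e)^{-n}$ in $\mu$-probability. This identifies the limit of $M$. The same argument applies to a centered extremal solution, so $M_0$ has the same limit.
\end{proof}

\begin{lemma}\label{Lem:hyper}
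Let $\psi\in\cH$ be bounded and nonnegative. Suppose that
\begin{equation}\label{eq:sub}
\E\Gamma(\psi,\psi^{k-1})\le Q\,\E\psi^k\qquad(2\le k\le4).
\end{equation}
Then $\norm\psi_4\le C\norm\psi_2$, with $C$ independent of $\psi$ and bounded along the sequence.
\end{lemma}
\begin{proof}
Apply \eqref{eq:Sob} to $\psi^{k/2}$. By \eqref{eq:sub},
\[
\norm\psi_{kQ/(Q-2)}^k\le\Bigl(\frac M{M_0}\Bigr)^{2/Q}\Bigl(1+\frac{k^2}{(k-1)(Q-2)}\Bigr)\norm\psi_k^k.
\]
By Lemma~\ref{Lem:mass} the factor is $e^{O(1/Q)}$. Starting from $k=2$, at most $Q$ iterations reach an exponent that is at least $4$.
\end{proof}

\begin{proposition}\label{Prop:main}
If $r$ is sufficiently large in terms of $n$, there is exactly one centered solution $u$ of index one, and $\dim\cZ_u=m+n+1$.
\end{proposition}
\begin{proof}
A centered extremal solution gives existence. If the proposition fails, then along a sequence with $r\to\infty$ one of the following occurs.
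\begin{enumerate}
\item[(A)] There are distinct centered solutions $u_1,u_2$ of index one. In this case put $\varphi=u_1-u_2$.
\item[(B)] There is a centered solution $u$ of index one with $\dim\cZ_u>m+n+1$. In this case put $u_1=u_2=u$, and choose $0\ne\varphi\in\cZ_u$ with $\E[(\varphi/u)F]=0$ for all $F\in\cF$. This is possible because the condition for $F=1$ is automatic.
\end{enumerate}
Subscripts $1,2$ indicate the objects associated with $u_1,u_2$. Set
\[
\psi_1=\varphi_+/u_1,\qquad\psi_2=\varphi_-/u_2,\qquad d=\norm{\tilde\varphi}>0.
\]
The functions $\psi_i$ are bounded: by $1$ in case (A), and by Lemma~\ref{Lem:bd} in case (B). In both cases
\[
-\Delta_G\varphi\le p\kappa u_1^{p-1}\varphi\ \text{ on }\{\varphi>0\},\qquad
-\Delta_G(-\varphi)\le p\kappa u_2^{p-1}(-\varphi)\ \text{ on }\{\varphi<0\}.
\]
In case (A) this is the convexity of $u\mapsto u^p$. Testing the equation for $\varphi$ with $u_i\psi_i^{k-1}$ and using \eqref{eq:gs} shows that $\psi_i$ satisfies \eqref{eq:sub} with respect to $\mu_i$.

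By Lemma~\ref{Lem:hyper}, we may apply Lemma~\ref{Lem:upper} with $\lambda=1$ to $\varphi_+$ and to $\varphi_-$. In particular $\norm{\psi_i}_{L^4(\mu_i)}=O(d)$. Add the two upper bounds and apply Proposition~\ref{Prop:spec} to $\varphi$. Since $\delta$ is arbitrary,
\begin{equation}\label{eq:one}
\ip{\cA\tilde\varphi}{\tilde\varphi}\le(1+o(1))d^2.
\end{equation}
We shall prove that $\norm{\Pi\tilde\varphi}=o(d)$. Together with \eqref{eq:gap}, this contradicts \eqref{eq:one}.

Let $F\in\cF$ with $\norm{e_0F}=1$. Thus $F=c_0+\sqrt{m+1}\,c\cdot\omega+c'\cdot y$, with $c_0^2+|c|^2+|c'|^2=1$. By \eqref{eq:Pk} and Lemma~\ref{Lem:rough}, $\norm F_{L^8(\mu_i)}=O(1)$. This bound, and all the estimates below, are uniform in $F$. By \eqref{eq:meas},
\[
\norm{\psi_i\tilde u_iF}^2=M_i\,\E_i[w_i^2\psi_i^2F^2]=O(d^2).
\]
Lemma~\ref{Lem:mass} and $w_i\approx1$ therefore give
\[
\ip{\psi_i\tilde u_i}{e_0F}=M_i^{1/2}\E_i[w_i^2\psi_iF]+o(d)=M_\infty^{-1/2}M_i\,\E_i[\psi_iF]+o(d).
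\]
As $\tilde\varphi=\psi_1\tilde u_1-\psi_2\tilde u_2$, it suffices to show that
\begin{equation}\label{eq:orth}
M_1\E_1[\psi_1F]-M_2\E_2[\psi_2F]=o(d).
\end{equation}
In case (B) the left side is zero.

In case (A), Lemma~\ref{Lem:mass} gives $d\to0$. We have $u_2=(1-\psi_1)u_1$ on $\{\varphi>0\}$, and $u_1=(1-\psi_2)u_2$ on $\{\varphi<0\}$. Centering and the two equations \eqref{eq:Y} give, respectively,
\[
\int_G(u_1^q-u_2^q)(F-c_0)\dd g=0,\qquad\int_Gu_1u_2\bigl(u_1^{p-1}-u_2^{p-1}\bigr)\dd g=0.
\]
Uniformly for $0\le a\le1$ and $1<p\le2$,
\[
\frac{1-(1-a)^q}q=a+O(a^2),\qquad\frac{(1-a)\bigl(1-(1-a)^{p-1}\bigr)}{p-1}=a+O(a^2).
\]
Insert these expansions with $a=\psi_1$ and $a=\psi_2$. The first identity shows that the left side of \eqref{eq:orth} is $O(d^2)$ for $F-c_0$, and the second does the same for the constant $c_0$. This proves \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1}, except {\rm(iii)}]
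Let $U_G$ be the centered solution of Proposition~\ref{Prop:main}. Similarities preserve the index, so Lemma~\ref{Lem:center} and Proposition~\ref{Prop:known} give (i). Nondegeneracy follows from \eqref{eq:lower}. An element of $K$ acts orthogonally on $x$ and linearly on $t$, and it preserves Haar measure and $\cE$. It therefore maps $U_G$ to a centered solution of index one, which must be $U_G$. This proves (ii).

Finally, $(S_G/\kappa)^{Q/2}$ is the mass $M_0$ computed with $\dd x\dd t$. By Lemma~\ref{Lem:mass} and \eqref{eq:Haar}, this mass is $(1+o(1))|\Sph^m|(4/Q)^{n/2}M_\infty$, which is \eqref{eq:const}.
\end{proof}

\section{One-dimensional second layer and global stability}\label{Sec6}

We return to a single group $G$, with no assumption on $r$.

\begin{proposition}\label{Prop:null}
Every extremal solution $u$ satisfies $\dim\cZ_u\le Q$.
\end{proposition}
\begin{proof}
Let $\psi$ satisfy \eqref{eq:eig} with $\E\psi^2=1$, and put $a_0=\sup\psi$. For $a>a_0$ define $I_j(a)=\E(a-\psi)^{-j}$. Testing \eqref{eq:eig} with $(a-\psi)^{1-Q}$ gives
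\[
\E\bigl[(a-\psi)^{-Q}\Gamma(\psi)\bigr]=\frac Q{Q-1}(aI_{Q-1}-I_{Q-2}).
\]
Apply \eqref{eq:Sob}, where now $M=M_0$, to $(a-\psi)^{-(Q-2)/2}$. The result is
\[
I_Q^{(Q-2)/Q}\le H:=\frac{I_{Q-2}+(Q-2)aI_{Q-1}}{Q-1}.
\]
Differentiation gives $H'=-(Q-2)aI_Q$, and hence $(H^{-2/(Q-2)})'\le2a$. Since $\E\psi=0$ and $\E\psi^2=1$, expansion at $a=\infty$ gives $H^{-2/(Q-2)}=a^2-(Q+1)+O(1/a)$. Integrating from infinity, we find $H^{-2/(Q-2)}\ge a^2-(Q+1)$. Therefore
\begin{equation}\label{eq:IQ}
I_Q(a)\le(a^2-Q-1)^{-Q/2}\qquad\text{for }a>\max\bigl(a_0,\sqrt{Q+1}\bigr).
\end{equation}
By Lemma~\ref{Lem:bd}, $I_Q(a_0+\delta)\ge c\delta^{-Q/2}\to\infty$ as $\delta\downarrow0$. Thus $a_0\le\sqrt{Q+1}$.

Let $\Psi=(\psi_1,\dots,\psi_k)$ be an $L^2(\mu)$-orthonormal family of solutions of \eqref{eq:eig}. Applying the bound to $e\cdot\Psi$ for every unit vector $e$ gives $|\Psi|^2\le Q+1$ everywhere. Hence $k=\E|\Psi|^2\le Q+1$.

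Suppose that $k=Q+1$. Then $\Psi/\sqrt{Q+1}$ is a smooth map from $G$ to $\Sph^Q$. Let $\nu$ be the image of $\mu$. By \eqref{eq:IQ},
\[
\int_{\Sph^Q}(b-e\cdot z)^{-Q}\dd\nu(z)\le(b^2-1)^{-Q/2},\qquad b>1,\quad e\in\Sph^Q.
\]
The function $(b^2-1)^{Q/2}(b-e\cdot z)^{-Q}$ of $e$ is the Jacobian of a M\"obius transformation of $\Sph^Q$, so its average is one. Averaging over $e$ shows that equality holds for every $e$ and $b$. Expanding in $1/b$, we see that $\nu$ has the moments of the uniform measure, and so it is uniform. But $\dim G=m+n<Q$, so the image of $G$ is a null set in $\Sph^Q$. This contradiction proves the proposition.
\end{proof}

The passage from nondegeneracy to stability follows Bianchi and Egnell \cite{BE}.

\begin{proposition}\label{Prop:stab}
If every extremal solution on $G$ is nondegenerate, then there are finitely many of them up to similarities, and \eqref{eq:BE} holds.
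\end{proposition}
\begin{proof}
Let $u$ be an extremal solution. The form $\int u^{p-1}\varphi^2\dd g$ is compact on $\dS(G)$, because $u^{p-1}\in L^{Q/2}(G)$. Hence $\cL_u$ is coercive on the $\cE$-orthogonal complement $N$ of $\R u\oplus\cZ_u$. The functional $\Def$ is $C^2$ near $u$, and Taylor's formula gives
\begin{equation}\label{eq:local}
\Def(u+\varphi)=\cL_u(\varphi)+o(\cE(\varphi))\ge c\,\cE(\varphi)\qquad\text{for small }\varphi\in N.
\end{equation}

The functions $a\,\cU_{\lambda,\xi}u$, with $(a,\lambda,\xi)$ in a small closed ball about $(1,1,e)$, form an embedded $C^1$ disc. By nondegeneracy, its tangent space at $u$ is $\R u\oplus\cZ_u$. If $f_j\to u$, a point of this disc nearest to $f_j$ is interior for large $j$. After a similarity and multiplication by a constant, we therefore have $f_j=u+\varphi_j$ with $\varphi_j\in N$ and $\varphi_j\to0$.

Suppose that \eqref{eq:BE} fails for every $c_G>0$. Then there are $f_j\notin\mathfrak M$ with $\cE(f_j)=1$ and
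\[
\Def(f_j)\big/\inf_{z\in\mathfrak M}\cE(f_j-z)\to0.
\]
The denominator is at most one, so the sequence is minimizing. By Proposition~\ref{Prop:known} and the preceding paragraph, after normalization a subsequence has the form $u+\varphi_j$. The denominator is then at most $\cE(\varphi_j)$, which contradicts \eqref{eq:local}.

Likewise, an infinite sequence of inequivalent extremal solutions would have a subsequence of the form $u+\varphi_j$ after normalization. Its deficit vanishes, so \eqref{eq:local} forces $\varphi_j=0$, again a contradiction.
\end{proof}

Proposition~\ref{Prop:stab} gives Theorem~\ref{Thm1}(iii) and completes the proof of that theorem.

\begin{proof}[Proof of Theorem~\ref{Thm2}]
When $n=1$, we have $Q=m+n+1$. Proposition~\ref{Prop:null} and \eqref{eq:lower} therefore show that every extremal solution is nondegenerate. Proposition~\ref{Prop:stab} gives finiteness and stability.

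Each similarity class of extremal solutions contains exactly one member with $\max u=1$, $\E x=0$ and $\E t=0$. The group $K$ permutes these finitely many functions continuously, so its identity component fixes each of them. Every other extremal solution is a translate of a dilate of one of these, and dilations commute with $K$.
\end{proof}

Two questions remain. The first is whether the rank condition in Theorem~\ref{Thm1} can be removed; our proof gives no explicit value of $r_0(n)$. For $n=1$ and small effective rank, Theorem~\ref{Thm2} gives finitely many similarity classes of extremals, and we have not shown that there is only one. The second is whether the index condition in Theorem~\ref{Thm1}(i) can be dropped. This would extend the classification problem of Garofalo and Vassilev \cite{GV01} from H-type groups to generic groups of step two.

\end{document}
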